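\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\nc}{\newcommand}
\nc{\GL}{\mathrm{GL}}\nc{\M}{\mathrm{M}}\nc{\Bun}{\mathrm{Bun}}
\nc{\End}{\mathrm{End}}\nc{\Hom}{\mathrm{Hom}}\nc{\Aut}{\mathrm{Aut}}
\nc{\Ind}{\mathrm{Ind}}\nc{\Fr}{\mathrm{Fr}}\nc{\Nm}{\mathrm{Nm}}
\nc{\St}{\mathrm{St}}\nc{\Std}{\mathrm{Std}}\nc{\Sym}{\mathrm{Sym}}
\nc{\bP}{\mathbb{P}}\nc{\bZ}{\mathbb{Z}}\nc{\bA}{\mathbb{A}}\nc{\bGm}{\mathbb{G}_m}
\nc{\bQl}{\overline{\mathbb{Q}}_\ell}\nc{\kb}{\overline{k}}\nc{\hG}{\check{G}}
\nc{\cA}{\mathcal{A}}\nc{\cH}{\mathcal{H}}\nc{\cL}{\mathcal{L}}\nc{\cM}{\mathcal{M}}
\nc{\cO}{\mathcal{O}}\nc{\cP}{\mathcal{P}}\nc{\cQ}{\mathcal{Q}}
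\nc{\cR}{\mathcal{R}}\nc{\cV}{\mathcal{V}}\nc{\sC}{\mathscr{C}}
\nc{\fh}{\mathfrak{h}}\nc{\fj}{\mathfrak{j}}\nc{\fq}{\mathfrak{q}}
\nc{\fr}{\mathfrak{r}}\nc{\fs}{\mathfrak{s}}\nc{\bK}{\mathbf{K}}\nc{\Xo}{X^\circ}

\title{Rigid local systems come from rigid automorphic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yun's rigid automorphic data produce Hecke eigensheaves whose eigenvalues are expected to be rigid local systems. The converse expectation is that every rigid local system is produced in this way; Kamgarpour and Yi confirmed it for hypergeometric sheaves. We prove it for $\GL_n$ over finite fields, with no restriction on the rank, the number of singular points, the wild ramification or the characteristic.

The local components of our data come from the theory of Bushnell and Kutzko. We show that, after extending the constants, every inertial type is detected by a character of $K_1$ of an order. This character is the trace function of a rank one character sheaf, which detects the same type over every unramified extension. Rigidity is then obtained by counting automorphic forms.
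\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Riemann observed that the hypergeometric equation can be recovered from its local monodromy. Local systems with this property are called rigid. Katz \cite{Ka} classified the tame ones by middle convolution, and Deligne and Arinkin extended his algorithm to irregular connections \cite{Ar}.

Let $k$ be a finite field of characteristic $p\neq\ell$. Let $X=\bP^1_k$, let $S\subset X$ be a non-empty finite set of closed points, and let $j:\Xo=X-S\hookrightarrow X$ be the inclusion. We call a geometrically irreducible $\bQl$-local system $E$ on $\Xo$ \emph{rigid} if
\begin{equation}\label{eq:rigid}
H^1(X_{\kb},j_*\mathcal{E}nd(E))=0.
\end{equation}
By \cite[Theorem 5.0.2]{Ka} and \cite{Fu}, this holds exactly when $E_{\kb}$ is determined by its local monodromy.

Rigidity has an automorphic counterpart, found by Heinloth--Ng\^o--Yun \cite{HNY} and developed by Yun \cite{Yun}. An automorphic datum is a collection of level structures equipped with rank one character sheaves. It is rigid if, in each component of the moduli stack of bundles, a single point can support equivariant sheaves. In favourable cases such a datum yields a Hecke eigensheaf, and the eigenvalue should be a rigid local system.

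The converse is formulated by Kamgarpour and Yi \cite[\S 1.4]{KY}: every rigid local system should be the eigenvalue of an eigensheaf arising from a rigid automorphic datum. They proved this for hypergeometric sheaves. We prove it for all $E$ satisfying \eqref{eq:rigid}. The analogous questions for other reductive groups, and for connections in characteristic zero, are not treated here.

\subsection{Rigid automorphic data for rigid local systems}
The terminology in the next statement is recalled in \S\ref{ss:recall}.

\begin{thm}[Theorems \ref{t:rigid} and \ref{t:hecke}]\label{t:main}
Let $E$ be a geometrically irreducible rigid local system of rank $n$ on $\Xo$. After a finite extension of $k$, there is an automorphic datum $(K_x,\cL_x)_{x\in S}$ for $\GL_n$, with $(K_x,\cL_x)$ constructed from the local monodromy of $E$ at $x$ alone, such that the following hold.

\textnormal{(i)} The datum is rigid: there is exactly one relevant bundle of each degree. Its automorphism group is the product of $\bGm$ and a connected unipotent group.

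\textnormal{(ii)} Over each finite extension of $k$, the cuspidal representation attached to $E$ is the only one containing the datum, up to twist by a character of the degree.

\textnormal{(iii)} The clean extensions from the relevant bundles form a Hecke eigensheaf with eigenvalue $E$.
\end{thm}

Thus the cuspidal representation attached to $E$ contains a form supported on one double coset in each degree. Evaluating the first Hecke operator at that coset expresses $E$ by a single integral.

\begin{cor}\label{c:integral}
For $E$ as above, there are a locally closed subvariety $Z$ of a $\bP^{n-1}$-bundle over $\Xo_{\kb}$, with projection $f:Z\to\Xo_{\kb}$, a rank one local system $\cM$ of finite order on $Z$, and an integer $c$, such that $Rf_!\cM\simeq E_{\kb}[-c]$.
\end{cor}

\subsubsection{Strategy of the proof}
The main step is local (Theorem \ref{t:local}). For each inertial type we find one group $K$ and one rank one character sheaf on it whose trace function detects the type, with multiplicity one, over \emph{every} finite extension of $k$. The types of Bushnell--Kutzko and Schneider--Zink \cite{BK93,BK99,SZ} do this over a single field, by representations of higher dimension.

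We replace those representations by a character of $K_1(R)$, where $R$ is an order. Such a character defines characters of all the groups $\GL_m(R)$. The unit group of $R\otimes_k k'$ embeds in $\GL_m(R)$ when $[k':k]=m$, and we use this embedding to reduce intertwining over $k'$ to intertwining over $k$.

Globally, Lafforgue's theorem \cite{La} and Katz's Euler characteristic argument then show that there is one equivariant function in each degree, up to scalars, over every finite field. This forces the relevant geometric point to be unique.

\subsection{Comparisons with previous works}
\begin{itemize}
\item Rigid automorphic data were found for Kloosterman sheaves in \cite{HNY}, for hypergeometric sheaves of rank two in \cite{Yun}, for all irreducible hypergeometric sheaves in \cite{KY}, and for Airy sheaves in \cite{JKY}. These local systems have at most three singular points, and rigidity is proved by analysing the bundles of each family explicitly. For hypergeometric sheaves the relevant bundle is the generic one. This fails for our data already in rank three (Example \ref{e:JP}).

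\item For tame monodromy our level structures are the expected parabolic ones; see Siemon \cite{Si}, who studies the relevant locus in a non-rigid example. Over $\mathbb{C}$, the tame analogue of Theorem \ref{t:main}(i) is close to Crawley-Boevey's results on indecomposable parabolic bundles \cite{CB04,CB10}. We do not use them.

\item Cunningham and Roe \cite{CR} geometrized Yu's tame supercuspidal types. Sawin and Templier \cite{ST} work with supercuspidal representations detected by a rank one character sheaf. For $\GL_n$, Theorem \ref{t:local} covers all inertial types, including those which do not come from Yu's construction.

\item Boyarchenko \cite{Bo} used the Dieudonn\'e determinant to define base change for characters of unipotent algebra groups. Proposition \ref{p:sheaf} is a form of that idea for arbitrary finite algebras.
\end{itemize}

\subsection{Structure of the article}
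Section \ref{s:data} gives the definitions and states the results, and the remaining sections prove them. We treat characters of $K_1$ in \S\ref{s:det}, the local theorem in \S\ref{s:local}, rigidity in \S\ref{s:rigid} and the Hecke property in \S\ref{s:hecke}.

\subsection{Notations}
We fix an isomorphism $\bQl\simeq\mathbb{C}$ and put $G=\GL_n$, with dual group $\hG$. Let $k_m\subset\kb$ be the extension of $k$ of degree $m$. For a $k$-vector space or algebra $A$ we write $A_m=A\otimes_kk_m$.

If a group $K$ acts on $\pi$ and $\gamma$ is a character of $K$, then $\pi^{K,\gamma}$ is the $\gamma$-eigenspace. An element $g$ of a larger group \emph{intertwines} $\gamma$ if $\gamma(x)=\gamma(g^{-1}xg)$ for all $x\in K\cap gKg^{-1}$. The symbol $\times$ between representations means normalized parabolic induction. The conjugate of a partition $\lambda$ is $\lambda'$. We write $\mu\le\lambda$ for the dominance order, which includes the condition $|\mu|=|\lambda|$.

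\section{Automorphic data attached to local systems}\label{s:data}

\subsection{Recollections on rigid automorphic data}\label{ss:recall}
We use the notions of \cite{Yun} in the simplified form of \cite[\S 6]{KY} and \cite[\S 2.1]{KXY}. Assume $S\subset X(k)$. Our automorphic data will consist, for each $x\in S$, of
\begin{itemize}
\item a connected subgroup $K_x$ of the positive loop group $L_x^+G$, containing a principal congruence subgroup $K_x^+$;
\item a rank one character sheaf $\cL_x$ on $K_x/K_x^+$, that is, a multiplicative local system.
\end{itemize}
Put $L=\prod_xK_x/K_x^+$ and $\cL=\boxtimes_x\cL_x$. Let $\Bun$ and $\Bun^+$ be the stacks of rank $n$ bundles on $X$ with level structures $(K_x)$ and $(K_x^+)$ respectively. Then $\Bun^+\to\Bun$ is an $L$-torsor. The connected components $\Bun^d$ and $\Bun^{+,d}$ are indexed by the degree $d\in\bZ$. Each $\cV\in\Bun(\kb)$ comes with a homomorphism $\Aut(\cV)\to L$, well defined up to conjugation.

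\begin{defe}
The bundle $\cV$ is \emph{relevant} if $\cL$ pulls back to a constant sheaf on $\Aut(\cV)^\circ$. The datum is \emph{rigid} if every $\Bun^d(\kb)$ contains exactly one relevant bundle up to isomorphism.
\end{defe}

\subsection{Determinantal characters}

\subsubsection{Finite algebras}
Let $A$ be a finite-dimensional $k$-algebra. Recall that $K_1(A)$ is the abelianization of $\varinjlim\GL_m(A)$. An automorphism $T$ of a finite free right $A$-module has a class $[T]\in K_1(A)$. Define
\[
\Nm_m:A_m^\times\to K_1(A)
\]
by sending $g$ to the class of left multiplication by $g$ on the right $A$-module $A_m$. This map factors through $K_1(A_m)$.

The units of $A$ form a connected algebraic group $\underline{A}^\times$ over $k$. Let $\Fr$ be its Frobenius. The Lang map $h\mapsto h^{-1}\Fr(h)$ is an $A^\times$-torsor. Hence a character $\gamma$ of $A^\times$ defines a rank one local system $\cL_\gamma$ of finite order on $\underline{A}^\times$, whose Frobenius trace at a point $h^{-1}\Fr(h)\in A_m^\times$ is $\gamma(\Fr^m(h)h^{-1})$.

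\begin{prop}\label{p:sheaf}
Let $\gamma$ be a character of $K_1(A)$, regarded also as a character of $A^\times$. The trace function of $\cL_\gamma$ on $A_m^\times$ is $\gamma\circ\Nm_m$. Consequently $\cL_\gamma$ is a character sheaf.
\end{prop}

\subsubsection{Orders}
Let $F=k(\!(t)\!)$ and $\cO=k[\![t]\!]$, and let $R$ be an $\cO$-order in $\M_n(F)$.

\begin{defe}
A \emph{determinantal character} of $R$ is a character $\gamma$ of $K_1(R/\mathfrak{a})$, for some open two-sided ideal $\mathfrak{a}$ of $R$.
\end{defe}

It defines characters $\gamma^{(m)}$ of $\GL_m(R)$ and characters $\gamma_m=\gamma\circ\Nm_m$ of $R_m^\times$. A basis of $k_m$ over $k$ gives an embedding $\M_n(F_m)\subset\M_m(\M_n(F))$, whose image is the centralizer of $k_m$. Under this embedding,
\begin{equation}\label{eq:embed}
R_m=\M_m(R)\cap\M_n(F_m),\qquad\gamma_m=\gamma^{(m)}|_{R_m^\times}.
\end{equation}

\begin{prop}\label{p:descent}
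If $g\in\GL_n(F_m)$ intertwines $\gamma_m$, then $g$ intertwines $\gamma^{(m)}$ as an element of $\GL_{nm}(F)$.
\end{prop}

Propositions \ref{p:sheaf} and \ref{p:descent} are proved in \S\ref{s:det}.

\subsection{Inertial types}
Let $I$ be the inertia group of $F$, which is also that of each $F_m$. The \emph{inertial type} of a Weil--Deligne representation $(r,N)$ is the function $\tau$ sending an irreducible smooth representation $\sigma$ of $I$ to the Jordan type $\tau(\sigma)$ of $N$ on $\Hom_I(\sigma,r)$. We write $\tilde\tau\le\tau$ if $\tilde\tau(\sigma)\le\tau(\sigma)$ for every $\sigma$. We call $\tau$ \emph{split} if each $\sigma$ occurring in it extends to the Weil group of $F$. Every inertial type becomes split after a finite extension of $k$.

A \emph{standard product} is a representation $\Pi=\delta_1\times\dots\times\delta_s$ with each $\delta_i$ irreducible and essentially square-integrable. It may be reducible. Its inertial type is that of the direct sum of the Langlands parameters of the $\delta_i$. Every irreducible generic representation is a standard product, and its parameter is this direct sum.

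The following theorem is proved in \S\ref{s:local}.

\begin{thm}\label{t:local}
Assume $|k|>2$, and let $\tau$ be a split inertial type of dimension $n$. There are an order $R\subset\M_n(\cO)$ and a determinantal character $\gamma$ of $R$ with the following properties. Let $m\ge1$, and let $\Pi$ be a standard product for $\GL_n(F_m)$ of inertial type $\tilde\tau$.

\textnormal{(i)} If $\Pi^{R_m^\times,\gamma_m}\neq0$, then $\tilde\tau\le\tau$.

\textnormal{(ii)} If $\tilde\tau=\tau$, then $\dim\Pi^{R_m^\times,\gamma_m}=1$.
\end{thm}

The pair $(R,\gamma)$ is defined in \eqref{eq:R} and depends on some choices. If $\tau$ is tame, then $R^\times$ is a parahoric subgroup whose block sizes are the parts of the partitions $\tau(\sigma)'$.

\subsection{Rigidity}\label{ss:rigid}
Let $E$ be as in Theorem \ref{t:main}. Extend $k$ so that $|k|>2$, $S\subset X(k)$, and the inertial type $\tau_x$ of $E$ at each $x\in S$ is split. Choose $(R_x,\gamma_x)$ for $\tau_x$ by Theorem \ref{t:local}.

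\begin{defe}
The \emph{automorphic datum of $E$} is $(K_x,\cL_{\gamma_x})_{x\in S}$, where $K_x\subset L_x^+G$ is the pro-algebraic group of units of $R_x$.
\end{defe}

Twisting by a rank one sheaf on $\operatorname{Spec}k$ does not change the datum, so we may assume that $\det E$ has finite order \cite[1.3.4]{De}. We use the Langlands correspondence for $\GL_n$ \cite[Th\'eor\`eme VI.9, Corollaire VII.5, Th\'eor\`eme VII.6]{La}. It matches irreducible local systems with determinant of finite order and cuspidal representations with central character of finite order. It agrees with the local correspondence at every place, and these local systems are pure of weight $0$. Let $\pi_m$ be the cuspidal representation attached to $E_{k_m}$.

For a given $m$, let $\bA$ be the ring of ad\`eles of $k_m(X)$. Put $K_\bA=\prod_{x\in S}R_{x,m}^\times\times\prod_{x\notin S}G(\cO_x)$, with the character $\gamma_\bA=\prod_{x\in S}\gamma_{x,m}$. Let $\sC_m$ be the space of all functions $f$ on $G(k_m(X))\backslash G(\bA)$ such that $f(g\kappa)=\gamma_\bA(\kappa)f(g)$ for $\kappa\in K_\bA$. Let $\sC_m^d\subset\sC_m$ be the subspace of functions supported on bundles of degree $d$.

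The next theorem is proved in \S\ref{s:rigid}.

\begin{thm}\label{t:rigid}
\textnormal{(i)} The cuspidal representations with a non-zero $(K_\bA,\gamma_\bA)$-eigenvector are the twists of $\pi_m$ by characters of the degree. The eigenspace in $\pi_m$ is spanned by one form $\varphi_m$.

\textnormal{(ii)} For all $m$ and $d$, the space $\sC_m^d$ is a line, spanned by the degree $d$ part of $\varphi_m$.

\textnormal{(iii)} The automorphic datum of $E$ is rigid. The relevant bundle $\cV_d$ of degree $d$ is defined over $k$, and $\Aut(\cV_d)$ is the product of $\bGm$ and a connected unipotent group.
\end{thm}

\begin{exam}\label{e:JP}
The unipotent factor can be non-trivial. Let $E$ be a Jordan--Pochhammer local system of rank three. It has four tame singular points, at each of which the monodromy is semisimple with eigenvalues of multiplicities $1$ and $2$. We can take each $K_x$ to be the stabilizer of a line in the fibre. Then $\Bun^1$ is irreducible of dimension $-9+8=-1$.

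On a dense open substack the bundle is $\cO_X(1)\oplus\cO_X^2$, and the four lines have distinct images in the quotient $\cO_X^2$. Their cross-ratio is a non-constant function. Hence no point of $\Bun^1$ is open, and $\dim\Aut(\cV_1)\ge2$.
\end{exam}

\subsection{Hecke eigensheaves and eigenvalues}\label{ss:hecke}
Let $j_d:O_d\hookrightarrow\Bun^{+,d}$ be the locally closed $L$-orbit lying over $\cV_d$. Then $O_d\simeq[\Aut(\cV_d)\backslash L]$. Since $\Aut(\cV_d)$ is connected and $\cV_d$ is relevant, $\cL$ descends to a rank one local system $\cL_d$ on $O_d$. Put
\[
\cA_d=j_{d,!}\cL_d[\dim O_d](\tfrac12\dim O_d).
\]

For a finite set $J$ and a representation $V$ of $\hG^J$, geometric Satake gives a Hecke functor $T_V$ from sheaves on $\Bun^+$ to sheaves on $(\Xo)^J\times\Bun^+$. A \emph{Hecke eigensheaf} with eigenvalue $E$ is a non-zero perverse sheaf $\cA$ with isomorphisms $T_V\cA\simeq V(E)\boxtimes\cA$. These must be natural in $V$ and compatible with composition and with restriction along maps of finite sets.

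\begin{thm}\label{t:hecke}
Each $\cA_d$ is an irreducible perverse sheaf and a clean extension from $O_d$. After twisting each $\cA_d$ by a rank one sheaf on $\operatorname{Spec}k$, the sheaf $\cA=\bigoplus_d\cA_d$ is a Hecke eigensheaf with eigenvalue $E$.
\end{thm}

This theorem and Corollary \ref{c:integral} are proved in \S\ref{s:hecke}.

\section{Characters of $K_1$: Proof of Propositions \ref{p:sheaf} and \ref{p:descent}}\label{s:det}

\subsection{Two lemmas on finite algebras}
Let $A$ be a finite-dimensional $k$-algebra and $\overline{A}=A\otimes_k\kb$.

\begin{lem}\label{l:norm}
Let $h\in\overline{A}^\times$, $g=h^{-1}\Fr(h)$ and $a=\Fr^m(h)h^{-1}$. Then $g\in A_m^\times$ if and only if $a\in A^\times$, and in that case $\Nm_m(g)=[a]$. In particular, the image of $\Nm_m$ contains the class of every element of $A^\times$.
\end{lem}

\begin{proof}
The first claim follows from $\Fr^m(g)=h^{-1}a^{-1}\Fr(a)\Fr(h)$. Assume $g\in A_m^\times$, and consider the automorphism $T_g(v)=g\Fr(v)$ of the right $A$-module $A_m$. Its $m$-th power is left multiplication by
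\[
\nu=g\Fr(g)\cdots\Fr^{m-1}(g)=h^{-1}ah.
\]
For a unit $b$, define $C_b(v_1,\dots,v_m)=(bv_m,v_1,\dots,v_{m-1})$.

The module $A_m\otimes_k\kb$ is a sum of $m$ copies of $\overline{A}$, indexed by the $k$-embeddings of $k_m$ in $\kb$. The map $T_g$ permutes them cyclically, and $T_g^m$ acts by $\nu$ on the copy indexed by the inclusion. Therefore
\[
(A_m,T_g)\otimes_k\kb\simeq(\overline{A}^m,C_\nu)\simeq(A^m,C_a)\otimes_k\kb.
\]
Apply the Noether--Deuring theorem to finite-dimensional right modules over $A[T]$. It gives $(A_m,T_g)\simeq(A^m,C_a)$. Hence $\Nm_m(g)[T_1]=[a][C_1]$ in $K_1(A)$. The case $h=1$ gives $[T_1]=[C_1]$, so $\Nm_m(g)=[a]$.

Finally, by Lang's theorem every $a\in A^\times$ has the form $\Fr^m(h)h^{-1}$.
\end{proof}

\begin{lem}\label{l:diag}
Let $1=e_1+\dots+e_s$ be a sum of orthogonal idempotents in $A$. Then $A^\times$ and $\prod_i(e_iAe_i)^\times$ have the same image in $K_1(A)$.
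\end{lem}

\begin{proof}
By refining the decomposition we may assume that the $e_i$ are primitive. The elementary units $1+x$, with $x\in e_iAe_j$ and $i\ne j$, have trivial class. Modulo its radical, $A$ is a product of matrix algebras over fields. By Gaussian elimination, elementary and diagonal units generate the unit group of this quotient. A unit congruent to $1$ modulo the radical is a product of a lower unipotent, a diagonal and an upper unipotent element. So elementary and diagonal units generate $A^\times$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sheaf}}
The formula for the trace function is Lemma \ref{l:norm}. It shows that the pullback of $\cL_\gamma$ by multiplication has the same trace functions as $\cL_\gamma\boxtimes\cL_\gamma$ over every $k_m$. These rank one local systems are therefore isomorphic, by Chebotarev's theorem. \hfill\qed

\subsection{Proof of Proposition \ref{p:descent}}
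Consider the order $B=\M_m(R)\cap g\M_m(R)g^{-1}$. It has two ring homomorphisms to $\M_m(R)$, namely $b\mapsto b$ and $b\mapsto g^{-1}bg$. Hence
\[
\xi(b)=\gamma^{(m)}(b)\,\gamma^{(m)}(g^{-1}bg)^{-1}\qquad(b\in B^\times)
\]
comes from a character of $K_1(A)$, where $A=B/t^cB$ and $c$ is large. We must show that $\xi$ is trivial on $A^\times$.

Since $g$ commutes with $k_m$, the order $B$ contains $k_m$. By \eqref{eq:embed}, the centralizer of $k_m$ in $B$ is $B^0=R_m\cap gR_mg^{-1}$. It is a direct summand of $B$ as a $k_m$-bimodule, so $A^0=B^0/t^cB^0$ is the centralizer of $k_m$ in $A$. By hypothesis, $\xi$ is trivial on $(A^0)^\times$.

Let $e_1,\dots,e_m$ be the primitive idempotents of $k_m\otimes_kk_m\subset A\otimes_kk_m=A_m$. Since $A_m=(k_m\otimes_kk_m)\otimes_{k_m}A$, the map $b\mapsto e_ib$ is an isomorphism of right $A$-modules $A\to e_iA_m$. The element $e_ib$ lies in $e_iA_me_i$ exactly when $b$ commutes with $k_m$. So the same map identifies the ring $A^0$ with $e_iA_me_i$. It follows that a diagonal unit of $A_m$ has the form $\sum_ie_ib_i$ with $b_i\in(A^0)^\times$, and that
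\[
\Nm_m\Bigl(\sum_ie_ib_i\Bigr)=\prod_i[b_i].
\]
Thus $\xi\circ\Nm_m$ is trivial on diagonal units. By Lemma \ref{l:diag} it is trivial on $A_m^\times$, and by Lemma \ref{l:norm} the character $\xi$ is trivial on $A^\times$. \hfill\qed

\section{Determinantal characters for inertial types: Proof of Theorem \ref{t:local}}\label{s:local}

Throughout this section $|k|>2$.

\subsection{Recollections on simple and semisimple characters}\label{ss:types}

\subsubsection{Simple characters}
An endo-class $\Theta$ of degree $d$ is \emph{totally ramified} if the field $F[\beta]$ of an underlying simple stratum is totally ramified over $F$. We include the trivial endo-class, for which $d=1$. Fix such a $\Theta$ and a simple character $\theta$ in $\GL_d(F)$ of class $\Theta$. Write its groups as $H^1=1+\fh\subset J^1=1+\fj$. We need the following known results. For the validity of \cite{BH96} in positive characteristic, see the introduction of \cite{BH14}.

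\begin{enumerate}
\item[(S1)] \cite[\S\S 3.1, 3.6, 5.1, 7.1]{BK93}. The sets $\fh,\fj$ are $\cO$-lattices with $t\in\fh$ and $\fj\fj\subset\fh$. Let $\theta(a)$ be the transfer of $\theta$ to the direct sum of $a$ copies of the stratum. It is a maximal simple character in $\GL_{ad}(F)$, whose groups $H^1\subset J^1\subset J$ are
\[
1+\M_a(\fh)\ \subset\ 1+\M_a(\fj)\ \subset\ \GL_a(k)\ltimes(1+\M_a(\fj)).
\]
It equals $\theta$ on each diagonal block and is trivial on upper and lower block unipotent matrices. There is a unique irreducible representation $\eta(a)$ of $1+\M_a(\fj)$ containing $\theta(a)$. It is $\theta(a)$-isotypic, of dimension $[\M_a(\fj):\M_a(\fh)]^{1/2}$.

\item[(S2)] \cite[\S 6.2]{BK93}. The supercuspidal representations of $\GL_d(F)$ of endo-class $\Theta$ are those containing $\theta$. Restricting the central character to $k^\times$ gives a bijection from their inertial classes to the characters $\omega$ of $k^\times$. We denote these classes by $[\Theta,\omega]$. A supercuspidal representation lies in a class of this form if and only if no non-trivial unramified twist fixes it. Equivalently, its parameter is irreducible on $I$.

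\item[(S3)] \cite[\S\S 7, 9]{BH96}, \cite[\S\S 2.3, 6.1, 6.2]{BH14}. The restriction of $\theta(m)$ to $1+\fh_m\subset1+\M_m(\fh)$ is a simple character $\theta_m$ in $\GL_d(F_m)$, with groups $1+\fh_m\subset1+\fj_m$. Its endo-class $\Theta_m$ is the unique lift of $\Theta$ to $F_m$. It is totally ramified of degree $d$ and determines $\Theta$. If a representation lies in $[\Theta,\omega]$, then the restriction of its parameter to the Weil group of $F_m$ corresponds to a representation in $[\Theta_m,\omega\circ\Nm_m]$.

\item[(S4)] \cite[\S 5]{SZ}; see also \cite[\S 5]{MS} and \cite[Theorem 5.6]{SeSt}. Let $\kappa$ be an extension of $\eta(a)$ to $J$. (Since $|k|>2$, any two extensions differ by a character of the determinant of $\GL_a(k)$, so $\kappa$ is a $\beta$-extension.) Consider the functor $\bK=\Hom_{J^1}(\kappa,-)$ from smooth representations of $\GL_{ad}(F)$ to representations of $\GL_a(k)$. There is a bijection $\omega\mapsto\fs_\omega$ from the characters of $k^\times$ to the inertial classes in (S2), with two properties.
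\begin{enumerate}
\item[(a)] If $\pi$ is irreducible and $\bK(\pi)$ shares a constituent with the principal series $\omega_1\times\dots\times\omega_a$, then $\pi$ has inertial support $(\fs_{\omega_1},\dots,\fs_{\omega_a})$.
\item[(b)] If $\rho_i\in\fs_{\omega_i}$ and $\mu_1+\dots+\mu_s=a$, then
\[
\bK\bigl(\St_{\mu_1}(\rho_1)\times\dots\times\St_{\mu_s}(\rho_s)\bigr)\simeq\St_{\mu_1}(\omega_1)\times\dots\times\St_{\mu_s}(\omega_s).
\]
\end{enumerate}
Here $\St_\mu(\rho)$ is the essentially square-integrable representation attached to $\rho$ and a segment of length $\mu$, and $\St_\mu(\omega)$ is the Steinberg representation of $\GL_\mu(k)$ twisted by $\omega\circ\det$.
\end{enumerate}

\subsubsection{Semisimple characters}
Let $\Theta_1,\dots,\Theta_r$ be distinct totally ramified endo-classes, of degrees $d_i$. Put $W_i=F^{d_i}$ and $W=\bigoplus_iW_i$. For $\mathbf{a}=(a_i)\in\bZ_{>0}^r$, put
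\[
W(\mathbf{a})=\bigoplus_iW_i^{a_i},\qquad M(\mathbf{a})=\prod_i\GL(W_i^{a_i}).
\]
If $\mathfrak{x}\subset\End(W)$ is the sum of its blocks $\mathfrak{x}_{ij}\subset\Hom(W_j,W_i)$, let $\mathfrak{x}(\mathbf{a})\subset\End(W(\mathbf{a}))$ be the sum of the blocks $\mathfrak{x}(\mathbf{a})_{ij}=\M_{a_i\times a_j}(\mathfrak{x}_{ij})$.

We use Stevens' semisimple characters \cite[\S 3]{St}; a reference valid for all $p$ is \cite[\S\S 4, 5]{Sk}. By the classification by endo-parameters \cite[Second Main Theorem]{Sk}, there is a semisimple character in $\GL(W)$ whose block restrictions $\theta_i$ are simple characters in $\GL(W_i)$ of classes $\Theta_i$. Write its groups as $H^1=1+\fh\subset J^1=1+\fj$. The lattices $\fh,\fj$ are the sums of their blocks and satisfy $\fj\fj\subset\fh$. Their diagonal blocks $\fh_{ii},\fj_{ii}$ are the lattices of $\theta_i$.

Repeat the $i$-th block of the underlying stratum $a_i$ times, and do the same to a defining sequence. This gives a semisimple stratum in $W(\mathbf{a})$, with groups $H^1(\mathbf{a})=1+\fh(\mathbf{a})$ and $J^1(\mathbf{a})=1+\fj(\mathbf{a})$. Let $\theta(\mathbf{a})$ be the transfer of our character to $H^1(\mathbf{a})$. It has the following properties, the second being the intertwining formula.
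\begin{enumerate}
\item[(S5)] It equals $\theta_i(a_i)$ on $1+\fh(\mathbf{a})_{ii}$, and is trivial on $1+\fh(\mathbf{a})_{ij}$ for $i\ne j$.
\item[(S6)] It is normalized by $J^1(\mathbf{a})$. Every element intertwining it lies in $J^1(\mathbf{a})M(\mathbf{a})J^1(\mathbf{a})$.
\end{enumerate}

\subsection{The case of one endo-class}\label{ss:one}
Let $\theta,\fh,\fj$ be as in (S1). A \emph{polarization} of $\theta$ is a pair $(\fr,\chi)$, where $\fr$ is a $k$-subspace with $\fh\subset\fr\subset\fj$ and $\dim\fj/\fr=\dim\fr/\fh$, and $\chi$ is a character of $1+\fr$ extending $\theta$.

Polarizations exist. Indeed, Halasi \cite{Ha} proved that if $\mathfrak{n}$ is a finite nilpotent $k$-algebra, then every irreducible representation of $1+\mathfrak{n}$ is induced from a character of $1+\mathfrak{n}'$, for some $k$-subalgebra $\mathfrak{n}'$. Applying this to a finite quotient of $\fj$, we write $\eta(1)=\Ind_{1+\fr}^{1+\fj}\chi$. The group $1+\fh$ acts by scalars, so it is contained in $1+\fr$ and $\chi$ extends $\theta$. The dimension of $\eta(1)$ gives the remaining condition.

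Fix a polarization. The ring $R_0=k\oplus\fr$ is local, and we extend $\chi$ to $R_0^\times$ trivially on $k^\times$. The Dieudonn\'e determinant $\det:\GL_a(R_0)\to(R_0^\times)^{\mathrm{ab}}$ gives a character $\chi\circ\det$ of $\GL_a(R_0)$. It is trivial on $\GL_a(k)$, and it extends $\theta(a)$ by (S1). For a smooth representation $\pi$ of $\GL_{ad}(F)$, put
\begin{equation}\label{eq:K}
\bK(\pi)=\pi^{1+\M_a(\fr),\,\chi\circ\det}.
\end{equation}
The subgroup $\GL_a(k)\subset\GL_a(R_0)$ acts on this space.

\begin{lem}\label{l:one}
\textnormal{(i)} The functor \eqref{eq:K} has properties \textnormal{(a)} and \textnormal{(b)} of \textnormal{(S4)}, with $\fs_\omega=[\Theta,\omega]$.

\textnormal{(ii)} The pair $(\fr_m,\chi\circ\Nm_m)$ is a polarization of $\theta_m$, and $\chi\circ\Nm_m$ is trivial on $k_m^\times$.
\end{lem}

\begin{proof}
(i) Let $\kappa=\Ind_{\GL_a(R_0)}^J(\chi\circ\det)$. Its restriction to $1+\M_a(\fj)$ contains $\theta(a)$ and has the dimension of $\eta(a)$, so it is $\eta(a)$. By Frobenius reciprocity, \eqref{eq:K} is the functor attached to $\kappa$ in (S4).

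It remains to identify $\fs_\omega$. A representation $\rho\in[\Theta,\omega]$ contains $\eta(1)$, hence a non-zero vector $v$ on which $R_0^\times$ acts by $\omega\chi$. Let $Q$ be the parabolic subgroup defining the product $\rho\times\dots\times\rho$ of $a$ factors. This product contains a function which is supported on $Q\cdot\GL_a(R_0)$, has value $v^{\otimes a}$ at $1$, and transforms by $(\omega\chi)\circ\det$. Thus $\omega\circ\det$ occurs in $\bK(\rho\times\dots\times\rho)$, and (a) gives $\rho\in\fs_\omega$.

(ii) The character $\chi\circ\Nm_m$ is the restriction of $\chi\circ\det$ from $\GL_m(R_0)$. So it is trivial on $k_m^\times$, and it extends $\theta_m$ by (S3). The condition on dimensions is preserved by extension of scalars.
\end{proof}

\subsection{Gluing several endo-classes}
Return to $\Theta_1,\dots,\Theta_r$, and choose a polarization $(\fr_{ii},\chi_i)$ of each $\theta_i$. Put
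\[
\fr_{ij}=\fj_{ij}\quad(i<j),\qquad\fr_{ij}=\fh_{ij}\quad(i>j),\qquad\fr=\bigoplus_{i,j}\fr_{ij}.
\]
Since $\fj\fj\subset\fh\subset\fr\subset\fj$, the set $\Gamma=1+\fr(\mathbf{a})$ is a group. It is normalized by $\prod_i\GL_{a_i}(k)$ and generated by its subgroups $\Gamma_{ij}=1+\fr(\mathbf{a})_{ij}$.

\begin{lem}\label{l:glue}
There is a unique character $\chi(\mathbf{a})$ of $\bigl(\prod_i\GL_{a_i}(k)\bigr)\ltimes\Gamma$ which equals $\chi_i\circ\det$ on each $\Gamma_{ii}$, and is trivial on $\prod_i\GL_{a_i}(k)$ and on $\Gamma_{ij}$ for $i\ne j$. It extends $\theta(\mathbf{a})$.
\end{lem}

\begin{proof}
Write $H=H^1(\mathbf{a})$ and $\theta=\theta(\mathbf{a})$. The map $1+x\mapsto x$ identifies $\Gamma/H$ with the additive group $\fr(\mathbf{a})/\fh(\mathbf{a})$. So $\Gamma/H$ is the direct product of the images of the $\Gamma_{ij}$. By (S6), $H/\ker\theta$ is central in $\Gamma/\ker\theta$.

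We claim that $\Gamma/\ker\theta$ is abelian. Consider commutators between two of the generating subgroups. The character $\theta$ kills $[\Gamma_{ii},\Gamma_{ii}]$, because $\theta_i(a_i)$ extends to a character of $\Gamma_{ii}$. It kills $[\Gamma_{ij},\Gamma_{ji}]$ for $i\neq j$, because one of these two groups lies in $H$. In every other case the commutator is trivial or lies in $H\cap\Gamma_{uv}$ for some $u\ne v$, and (S5) applies. This proves the claim.

Multiplication is therefore a surjective homomorphism $H\times\prod_{i,j}\Gamma_{ij}\to\Gamma/\ker\theta$. Every component of an element of its kernel lies in $H$. The prescribed characters of the $\Gamma_{ij}$ agree with $\theta$ on $H\cap\Gamma_{ij}$, so their product with $\theta$ descends to $\Gamma/\ker\theta$. Conjugation by $\prod_i\GL_{a_i}(k)$ preserves each $\Gamma_{ij}$ and its character. Hence the resulting character of $\Gamma$ extends as required.
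\end{proof}

\subsection{Definition of $(R,\gamma)$}
Let $\tau$ be a split inertial type, and let $\Sigma$ be the set of $\sigma$ occurring in it. Each $\sigma\in\Sigma$ extends to the Weil group, uniquely up to unramified twist. By (S2), it determines a class $[\Theta_{i(\sigma)},\omega_\sigma]$, where $\Theta_1,\dots,\Theta_r$ are the distinct endo-classes which arise. Distinct $\sigma$ give distinct pairs $(i(\sigma),\omega_\sigma)$. Put
\[
a_i=\sum_{i(\sigma)=i}|\tau(\sigma)|,\qquad\text{so that}\quad\dim W(\mathbf{a})=n.
\]
Let $\fq_i\subset\M_{a_i}(k)$ be the algebra of block upper triangular matrices whose block sizes are the parts of the partitions $\tau(\sigma)'$ with $i(\sigma)=i$, in any order. Let $\fq=\prod_i\fq_i$. Let $\omega$ be the character of $K_1(\fq)$ given by $\omega_\sigma\circ\det$ on each diagonal block belonging to $\sigma$. We define
\begin{equation}\label{eq:R}
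R=\fq\oplus\fr(\mathbf{a}),\qquad\gamma^{(m)}=\chi(m\mathbf{a})\cdot\omega\quad\text{on}\quad\GL_m(R)=\GL_m(\fq)\ltimes(1+\fr(m\mathbf{a})).
\end{equation}
Here we have identified $W(\mathbf{a})^m$ with $W(m\mathbf{a})$.

The ring $R$ is an $\cO$-order, since $tR\subset\fh(\mathbf{a})$. In a suitable basis it is contained in $\M_n(\cO)$. By the uniqueness in Lemma \ref{l:glue}, $\gamma^{(m+1)}$ restricts to $\gamma^{(m)}$. Triangular factorization shows that $\gamma^{(m)}$ is trivial on $1+t^c\M_m(R)$, for some $c$ independent of $m$. So the $\gamma^{(m)}$ define a determinantal character $\gamma$ of $R$.

\subsection{Jacquet modules}
Fix $m$, and put $K=R_m^\times$. Let $MU\subset\GL_n(F_m)$ be the block upper triangular parabolic subgroup for the decomposition $W(\mathbf{a})=\bigoplus_iW_i^{a_i}$, and let $U^-$ be opposite to $U$. The off-diagonal blocks of $R$ lie in its radical. Hence
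\begin{equation}\label{eq:iwahori}
K=(K\cap U)(K\cap M)(K\cap U^-).
\end{equation}
The character $\gamma_m$ is trivial on the two outer factors, since it factors through $K_1$.

\begin{lem}\label{l:unip}
If $u\in U$ intertwines $\gamma_m$, then $u\in K$.
\end{lem}

\begin{proof}
By Proposition \ref{p:descent}, $u$ intertwines $\gamma^{(m)}$ in $\GL(W(m\mathbf{a}))$. So it intertwines $\theta(m\mathbf{a})$, and (S6) gives $u\in J^1M(m\mathbf{a})J^1$, where $J^1=J^1(m\mathbf{a})$. The group $J^1$ has a block triangular factorization in either order. Thus $u=v_1bv_2$, with $v_1,v_2\in J^1$ block upper unipotent and $b$ block lower triangular.

As $u$ is block upper unipotent, $b=1$ and $u\in J^1$. Since $\fr_{ij}=\fj_{ij}$ for $i<j$, we get $u\in\GL_m(R)$. By \eqref{eq:embed}, $u\in K$.
\end{proof}

The next lemma is the usual argument for covers, cf. \cite[\S 7]{BK98}.

\begin{lem}\label{l:jacquet}
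Let $\Pi$ be a representation of $\GL_n(F_m)$ of finite length. Projection to the Jacquet module induces an isomorphism
\[
\Pi^{K,\gamma_m}\xrightarrow{\ \sim\ }(\Pi_U)^{K\cap M,\gamma_m}.
\]
\end{lem}

\begin{proof}
Let $e$ be the projector onto $\Pi^{K,\gamma_m}$. We have $ege=0$ unless $g$ intertwines $\gamma_m$. Let $U_0\supset K\cap U$ be a compact open subgroup of $U$, and let $e_{U_0}$ be the average over $U_0$. Lemma \ref{l:unip} gives
\[
e\,e_{U_0}\,e=[U_0:K\cap U]^{-1}e.
\]
If $v=ev$ has zero image in $\Pi_U$, then $e_{U_0}v=0$ for large $U_0$, and so $v=0$. This proves injectivity.

The target is finite-dimensional and stable under the centre of $M$. Lift it to a finite-dimensional subspace $Y\subset\Pi^{K\cap M,\gamma_m}$. An open subgroup of $U^-$ fixes $Y$, so there is a central element $z\in M$ such that $K\cap U^-$ fixes $zY$. The space $zY$ still maps onto the target. For $w\in zY$, \eqref{eq:iwahori} gives $ew=e_{K\cap U}w$, and this has the same image as $w$ in $\Pi_U$. This proves surjectivity.
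\end{proof}

\subsection{Conclusion of the proof}
By Lemma \ref{l:one}(ii), we may apply \S\ref{ss:one} over $F_m$ to the $i$-th factor $\GL_{a_id_i}(F_m)$ of $M$. Let $\bK_i$ be the resulting functor \eqref{eq:K}. By \eqref{eq:R}, for a representation $\bigotimes_i\Pi_i$ of $M$ we have
\begin{equation}\label{eq:levi}
\Bigl(\bigotimes_i\Pi_i\Bigr)^{K\cap M,\gamma_m}=\bigotimes_i\bK_i(\Pi_i)^{\fq_{i,m}^\times,\,\omega\circ\Nm_m}.
\end{equation}
By (S3), the inertial class over $F_m$ corresponding to $\sigma\in\Sigma$ is $\fs_\sigma=[\Theta_{i(\sigma),m},\omega_\sigma\circ\Nm_m]$. If the $\Pi_i$ are irreducible and \eqref{eq:levi} is non-zero, then property (a) in Lemma \ref{l:one}(i) gives:
\begin{itemize}
\item[$(*)$] the inertial support of $\Pi_i$ consists of the $\fs_\sigma$ with $i(\sigma)=i$, each repeated $|\tau(\sigma)|$ times.
\end{itemize}

Now let $\Pi$ be a standard product of type $\tilde\tau$. If $\Pi^{K,\gamma_m}\ne0$, then Lemma \ref{l:jacquet} and $(*)$ show that $|\tilde\tau(\sigma)|=|\tau(\sigma)|$ for every $\sigma$. So we may assume this equality in proving both assertions. Each factor of $\Pi$ is then of the form $\St_\mu(\rho)$ with $\rho\in\fs_\sigma$ for some $\sigma\in\Sigma$. The lengths $\mu$ belonging to $\sigma$ are the parts of $\tilde\tau(\sigma)$.

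Let $\Pi_i$ be the product of the factors with $i(\sigma)=i$. Then $\Pi$ has the same composition factors as $\Pi_1\times\dots\times\Pi_r$. By the geometric lemma, the Jacquet module of this product has a filtration in which one term is an unramified twist of $\bigotimes_i\Pi_i$. No constituent of any other term satisfies $(*)$. Thus $\dim\Pi^{K,\gamma_m}$ is the dimension of \eqref{eq:levi}.

We compute this dimension by property (b) in Lemma \ref{l:one}(i) and Frobenius reciprocity in $\GL_{a_i}(k_m)$. For fixed $i$, the characters $\omega_\sigma\circ\Nm_m$ are distinct, so the answer is a product over $\sigma$. In terms of symmetric functions, a product of trivial representations corresponds to a complete function $h_\nu$, and a product of Steinberg representations to an elementary function $e_\mu$. We obtain
\[
\dim\Pi^{K,\gamma_m}=\prod_{\sigma\in\Sigma}\langle h_{\tau(\sigma)'},e_{\tilde\tau(\sigma)}\rangle.
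\]
The number $\langle h_{\lambda'},e_\mu\rangle$ counts matrices of zeros and ones with row sums $\mu$ and column sums $\lambda'$. It vanishes unless $\mu\le\lambda$, and equals $1$ if $\mu=\lambda$ \cite[I, \S 6]{Mac}. This proves Theorem \ref{t:local}. \hfill\qed

\section{Rigidity of the automorphic datum: Proof of Theorem \ref{t:rigid}}\label{s:rigid}

We keep the notations of \S\ref{ss:rigid}.

\subsection{Local systems of smaller type}
The following is Katz's argument \cite[Theorem 5.0.2]{Ka}, with the Jordan types allowed to degenerate.

\begin{lem}\label{l:katz}
Let $E'$ be a local system of rank $n$ on $\Xo_{k_m}$ whose inertial type at each $x\in S$ is $\le\tau_x$. Then $E'_{\kb}\simeq E_{\kb}$.
\end{lem}

\begin{proof}
We work over $\kb$. We have
\[
\chi(X,j_*(E^\vee\otimes E'))=\chi_c(\Xo,E^\vee\otimes E')+\sum_{x\in S}\dim\Hom_{I_x}(E,E').
\]
The representations of wild inertia on $E$ and $E'$ are isomorphic. By the Grothendieck--Ogg--Shafarevich formula, the first term on the right does not change if $E'$ is replaced by $E$.

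Suppose that $\sigma$ has Jordan types $\lambda$ in $E$ and $\mu$ in $E'$ at $x$. Its contribution to the second term is $\sum_i\lambda'_i\mu'_i$. Since $\mu\le\lambda$, we have $\mu'\ge\lambda'$, and so
\[
\sum_i\lambda_i'(\mu_i'-\lambda_i')=\sum_i(\lambda'_i-\lambda'_{i+1})\sum_{u\le i}(\mu'_u-\lambda'_u)\ge0.
\]
Therefore $\chi(X,j_*(E^\vee\otimes E'))\ge\chi(X,j_*\mathcal{E}nd(E))=2$, by \eqref{eq:rigid}. So $H^0$ or $H^2$ is non-zero, which gives a non-zero map $E\to E'$ or $E'\to E$. It is an isomorphism, because $E$ is irreducible and the ranks agree.
\end{proof}

\subsection{Automorphic forms}
Fix $m$ and an id\`ele $z\in\bA^\times$ of degree one.

\begin{lem}\label{l:eis}
Let $\varpi_1,\dots,\varpi_s$ be cuspidal representations of groups $\GL_{n_i}(\bA)$, with $\sum n_i=n$. If $\varpi_1\times\dots\times\varpi_s$ has a non-zero $(K_\bA,\gamma_\bA)$-eigenvector, then $s=1$ and $\varpi_1$ is a twist of $\pi_m$ by a character of the degree.
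\end{lem}

\begin{proof}
Twisting the $\varpi_i$ by characters of the degree does not affect the hypothesis. So we may assume that their central characters have finite order. They are unramified outside $S$, and hence correspond to local systems $E_i$ on $\Xo_{k_m}$.

Local components of cuspidal representations are generic. Therefore, at $x\in S$, the product $\varpi_{1,x}\times\dots\times\varpi_{s,x}$ is a standard product with the inertial type of $E'=\bigoplus_iE_i$. This type is $\le\tau_x$ by Theorem \ref{t:local}(i). By Lemma \ref{l:katz}, $E'$ is geometrically isomorphic to $E$. Thus $s=1$, and $E_1$ is a twist of $E$ by a rank one sheaf on $\operatorname{Spec}k_m$.
\end{proof}

\begin{lem}\label{l:cusp}
Every function in $\sC_m$ is cuspidal.
\end{lem}

\begin{proof}
Let $f\in\sC_m$ be non-zero. Choose a minimal standard parabolic subgroup $Q=MU$ for which the constant term $f_Q$ is non-zero, and choose $g$ with $f_Q(g)\ne0$. We show that $Q=G$.

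Let $M(\bA)^1$ be the subgroup of elements of degree zero in each factor of $M$. By minimality, $\phi(h)=f_Q(hg)$ is a non-zero smooth cuspidal function on $M(k_m(X))\backslash M(\bA)^1$. The compact group $K'=Q(\bA)\cap gK_\bA g^{-1}$ maps to $M(\bA)^1$. It acts on $\phi$ by the character $\gamma'(\kappa)=\gamma_\bA(g^{-1}\kappa g)$.

Let $\Xi$ be the group generated by the scalar $z$ in each factor of $M$. Extend $\phi$ to a $\Xi$-invariant function on $M(\bA)$, vanishing outside $\Xi M(\bA)^1$. The space of smooth $\Xi$-invariant cuspidal functions is a direct sum of cuspidal representations. So one of them, say $\varpi=\bigotimes_i\varpi_i$, contains a non-zero $(K',\gamma')$-eigenvector $v$.

Now $\Ind_{Q(\bA)}^{G(\bA)}\varpi$ contains a $(K_\bA,\gamma_\bA)$-eigenvector supported on $Q(\bA)gK_\bA$, with value $v$ at $g$. Lemma \ref{l:eis} gives $Q=G$.
\end{proof}

\subsubsection{Proof of Theorem \ref{t:rigid}(i) and (ii)}
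The local components of $\pi_m$ are generic. They are unramified outside $S$ and have type $\tau_x$ at $x\in S$. By Theorem \ref{t:local}(ii), the $(K_\bA,\gamma_\bA)$-eigenspace of $\pi_m$ is a line. Together with Lemma \ref{l:eis}, this proves (i).

For (ii), we may twist $\pi_m$ so that $z$ acts trivially on it. Translation by $z$ changes the degree by $\pm n$. So the space of $z$-invariant functions in $\sC_m$ is identified with $\bigoplus_{d\bmod n}\sC_m^d$. By Lemma \ref{l:cusp}, part (i) and multiplicity one for $\GL_n$, it is also the sum of the eigenspaces in the representations $\pi_m\otimes\zeta^{\deg}$ with $\zeta^n=1$.

These $n$ representations are distinct, because $E$ is geometrically irreducible. Hence the functions $\varphi_m\zeta^{\deg}$ form a basis. By Fourier inversion on $\bZ/n\bZ$, so do the restrictions of $\varphi_m$ to the $n$ classes of degrees modulo $n$. This proves (ii). \hfill\qed

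\subsection{Proof of Theorem \ref{t:rigid}(iii)}
Let $\cR\subset\M_n(\cO_X)$ be the sheaf of orders which equals $\M_n(\cO_X)$ on $\Xo$ and has completion $R_x$ at $x\in S$. Then $\Bun$ classifies locally free right $\cR$-modules of rank one. In particular, $\Aut(\cV)$ is the unit group of the finite-dimensional algebra $\End(\cV)$, and so is connected. Its map to $L$ is induced by ring homomorphisms.

Since the $K_x$ are connected, the isomorphism classes in $\Bun(k_m)$ are the elements of the set $G(k_m(X))\backslash G(\bA)/K_\bA$. The double coset of $\cV$ supports a non-zero function in $\sC_m$ if and only if $\gamma_\bA$ is trivial on $\Aut(\cV)(k_m)$. By (ii), exactly one class in $\Bun^d(k_m)$ has this property.

\subsubsection{Existence}
Let $\cV_d$ be this class for $m=1$. The Lang torsor is functorial for homomorphisms of connected groups over $k$. So the pullback of $\cL$ to $\Aut(\cV_d)$ is the local system attached to the restriction of $\gamma_\bA$ to $\Aut(\cV_d)(k)$. This character is trivial, so $\cV_d$ is relevant.

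\subsubsection{Uniqueness}
A relevant bundle $\cV\in\Bun^d(\kb)$ is defined over some $k_m$. The pullback of $\cL$ to the connected group $\Aut(\cV)$ is geometrically constant and has trace $1$ at the identity. So its trace function is $1$. By Proposition \ref{p:sheaf}, this says that $\gamma_\bA$ is trivial on $\Aut(\cV)(k_m)$. The same argument applies to $\cV_d$. Hence $\cV\simeq\cV_d$ over $k_m$.

\subsubsection{Automorphisms}
It suffices to show that $\cV_d$ is indecomposable over $\kb$, since $\End(\cV_d)$ is then local with residue field $k$. Suppose that $\cV_d=\cV'\oplus\cV''$ over some $k_m$, where the summands have generic lengths $n',n''>0$. Enlarging $m$, choose $y\in\Xo(k_m)$. For $c\gg0$,
\[
\cV=\cV'(cn''y)\oplus\cV''(-cn'y)
\]
is a point of $\Bun^d(k_m)$ which is not isomorphic to $\cV_d$.

The character $\gamma_\bA$ of $\Aut(\cV)(k_m)$ factors through $K_1(\End(\cV))$. It is trivial on the automorphisms preserving both summands, because these are also automorphisms of $\cV_d$. By Lemma \ref{l:diag}, it is trivial on $\Aut(\cV)(k_m)$. This contradicts (ii). \hfill\qed

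\section{The Hecke eigenvalue: Proof of Theorem \ref{t:hecke}}\label{s:hecke}

A twist of $E$ by a sheaf on $\operatorname{Spec}k$ is compensated by twisting the $\cA_d$ by its powers. So we continue to assume that $\det E$ has finite order; then $E$ is pure of weight $0$. The reduction to sheaves on the curve follows \cite[\S 4]{HNY} and \cite[\S 4]{Yun}. As our orbits need not be open, we control cohomological degrees by weights.

\subsection{Equivariant sheaves}
Let $Y$ be a variety over $k$. Call a complex $\cQ$ on $Y\times\Bun^+$ \emph{equivariant} if its pullback by the action of $L$ is isomorphic to $\cQ\boxtimes\cL$. Restrict this isomorphism to the automorphism group of a point of $\Bun$. We see that the stalks of $\cQ$ vanish over bundles which are not relevant. By duality, so do its costalks.

In particular $j_{d,!}\cL_d=j_{d,*}\cL_d$. So $\cA_d$ is an intermediate extension. It is perverse, geometrically irreducible and pure of weight $0$.

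\begin{lem}\label{l:equiv}
The functor $\cP\mapsto\cP\boxtimes\cA_d$ is an equivalence from perverse sheaves on $Y$ to the full subcategory of equivariant perverse sheaves on $Y\times\Bun^{+,d}$.
\end{lem}

\begin{proof}
An equivariant perverse sheaf $\cQ$ is the clean extension of a perverse sheaf on $Y\times O_d$. Choose a $k$-point of $O_d$. The orbit map $Y\times L\to Y\times O_d$ is smooth with connected fibres, so shifted pullback along it is fully faithful on perverse sheaves \cite[4.2.5]{BBD}. By equivariance, the pullback of $\cQ$ is a shift of $\cP\boxtimes\cL$, where $\cP$ is a shift of the restriction of $\cQ$ to the chosen point. The lemma follows.
\end{proof}

\subsection{Hecke functors with one leg}
Let $V$ be a representation of $\hG$ of degree $e$, meaning that the scalars act by their $e$-th power. With the usual normalizations, $T_V$ has the following properties.
\begin{itemize}
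\item The complex $T_V\cA_d$ lives on $\Xo\times\Bun^{+,d+e}$. It is equivariant, and locally acyclic over $\Xo$.
\item The complex $T_V\cA_d[1]$ is the direct image, under a projective morphism, of a perverse sheaf which is pure of weight $1$.
\item On trace functions, $T_V$ acts as $(-1)^{(n-1)e}$ times the spherical Hecke operator attached to $V$.
\end{itemize}

By Lemma \ref{l:equiv}, we can write
\[
{}^p\!H^i(T_V\cA_d[1])=\cH^i_{V,d}[1]\boxtimes\cA_{d+e}.
\]
The vanishing cycles functor is exact for the perverse $t$-structure, so these perverse sheaves are again locally acyclic over $\Xo$. Thus each $\cH^i_{V,d}$ is a local system. It is pure of weight $i$ by \cite{De} and \cite[5.4.4]{BBD}. By the relative hard Lefschetz theorem \cite[5.4.10]{BBD}, $\cH^{i}_{V,d}$ and $\cH^{-i}_{V,d}$ have the same rank.

Write $t_\cQ$ for the trace function of $\cQ$, and put $t_{V,d}=\sum_i(-1)^it_{\cH^i_{V,d}}$. By Theorem \ref{t:rigid}(ii), the trace function of $\cA_d$ over $k_m$ is $c_{m,d}$ times the degree $d$ part of $\varphi_m$, for some $c_{m,d}\ne0$. The form $\varphi_m$ has Hecke eigenvalues $t_{V(E)}$. Therefore, on $\Xo(k_m)$,
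\begin{equation}\label{eq:trace}
t_{V,d}=(-1)^{(n-1)e}\,\frac{c_{m,d}}{c_{m,d+e}}\;t_{V(E)}.
\end{equation}

\begin{lem}\label{l:std}
Up to twist by a rank one sheaf of weight $0$ on $\operatorname{Spec}k$, we have $T_{\Std}\cA_d\simeq E\boxtimes\cA_{d+1}$.
\end{lem}

\begin{proof}
By \eqref{eq:trace}, $t_{\Std,d}(y)\,t_E(y')=t_E(y)\,t_{\Std,d}(y')$ for all $m$ and all $y,y'\in\Xo(k_m)$. Apply Chebotarev's theorem and separate the weights. We find that $\cH^i_{\Std,d}\boxtimes E$ and $E\boxtimes\cH^i_{\Std,d}$ have the same semisimplification, for each $i$. Restricting to a geometric fibre of the second projection shows that every geometric constituent of $\cH^i_{\Std,d}$ is $E$. In the same way, every geometric constituent of $\cH^u_{\Std^\vee,d+1}$ is $E^\vee$.

The constants in \eqref{eq:trace} cancel in the product $t_{\Std,d}\,t_{\Std^\vee,d+1}$. So, in the Grothendieck group of local systems,
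\[
\sum_{i,u}(-1)^{i+u}\,[\cH^i_{\Std,d}\otimes\cH^u_{\Std^\vee,d+1}]=[E\otimes E^\vee].
\]
The term indexed by $(i,u)$ has weight $i+u$, so it vanishes unless $i+u=0$. Hence there is exactly one $i$ with $\cH^i_{\Std,d}\neq0$, and exactly one $u$ with $\cH^u_{\Std^\vee,d+1}\ne0$. The two ranks are multiples of $n$ with product $n^2$, so both equal $n$. Hard Lefschetz forces $i=0$. Thus $\cH^0_{\Std,d}$ is geometrically isomorphic to $E$ and has weight $0$, and the lemma follows.
\end{proof}

Starting from $\cA_0$, twist the $\cA_d$ successively so as to obtain an isomorphism
\[
\epsilon:T_{\Std}\cA\simeq E\boxtimes\cA.
\]
The twists have weight $0$, so the discussion above, including \eqref{eq:trace}, remains valid.

\subsection{Hecke functors with several legs}
Iterating $\epsilon$ gives isomorphisms
\[
\epsilon_r:T_{\Std^{\boxtimes r}}\cA\simeq E^{\boxtimes r}\boxtimes\cA,
\]
compatible with composition. As in \cite[\S 1]{FGV}, the point to check is symmetry in two legs.

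\begin{lem}
The isomorphism $\epsilon_r$ is equivariant for the symmetric group $S_r$.
\end{lem}

\begin{proof}
Adjacent transpositions generate $S_r$, so we may assume $r=2$. The sheaf $E\boxtimes E\boxtimes\cA_{d+2}$ has only scalar endomorphisms. Hence the two $S_2$-equivariant structures on it differ by a sign. Restrict to the diagonal and take anti-invariants. We find that $T_{\wedge^2\Std}\cA_d$ is $\wedge^2E\boxtimes\cA_{d+2}$ if the sign is $+1$, and $\Sym^2E\boxtimes\cA_{d+2}$ if the sign is $-1$.

The representations $\wedge^2\Std$ and $\Std\otimes\Std$ have the same degree. So \eqref{eq:trace} and $\epsilon_2$ give, over every $k_m$,
\[
t_{\wedge^2\Std,d}\;t_{E\otimes E}=t_{\Std\otimes\Std,d}\;t_{\wedge^2E}=t_{E\otimes E}\;t_{\wedge^2E}.
\]
Local systems with the same trace functions have the same rank. This excludes $\Sym^2E$.
\end{proof}

\subsubsection{Conclusion of the proof}
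Restricting the $\epsilon_r$ to partial diagonals gives isomorphisms $T_V\cA\simeq V(E)\boxtimes\cA$ for all $V=\Std^{\otimes r_1}\boxtimes\dots\boxtimes\Std^{\otimes r_s}$. They are compatible with composition and with maps of finite sets. By Schur--Weyl duality, the morphisms between such representations are spanned by permutations. So the lemma shows that these isomorphisms are natural in $V$. Passing to direct sums and summands, we obtain the eigensheaf structure for all polynomial representations.

For an arbitrary representation $V$ of $\hG^J$, choose a power $D$ of $\det^{\boxtimes J}$ such that $D$ and $V\otimes D$ are polynomial. The Hecke functor of $D$ acts on sheaves on $(\Xo)^J\times\Bun^+$ by an equivalence, namely twisting the bundle by a divisor supported at the legs. So there is a unique isomorphism $T_V\cA\simeq V(E)\boxtimes\cA$ compatible with those for $D$ and $V\otimes D$. Its independence of $D$, and each required compatibility, can be checked after applying such an equivalence. They then follow from the polynomial case. This proves Theorem \ref{t:hecke}, and with it Theorem \ref{t:main}. \hfill\qed

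\subsection{Proof of Corollary \ref{c:integral}}
Fix a $\kb$-point $\cV^+$ of $O_1$. The part of the Hecke correspondence for $\Std$ lying over $\Xo\times\{\cV^+\}$ is a $\bP^{n-1}$-bundle over $\Xo_{\kb}$, and it maps to $\Bun^{+,0}$. Let $Z$ be the reduced preimage of $O_0$, and let $\cM$ be the pullback of $\cL_0$ to $Z$. By proper base change, the restriction of $T_{\Std}\cA_0$ to $\Xo_{\kb}\times\{\cV^+\}$ is a shift of $Rf_!\cM$. By Lemma \ref{l:std}, it is also a shift of $E_{\kb}$. \hfill\qed

\begin{thebibliography}{BH96}

\bibitem[Ar]{Ar} D. Arinkin, \emph{Rigid irregular connections on $\bP^1$}, Compos. Math. 146 (2010).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bo]{Bo} M. Boyarchenko, \emph{Base change maps for unipotent algebra groups}, preprint (2006).

\bibitem[BH96]{BH96} C. Bushnell, G. Henniart, \emph{Local tame lifting for $\GL(N)$. I: Simple characters}, Publ. Math. IH\'ES 83 (1996).

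\bibitem[BH14]{BH14} C. Bushnell, G. Henniart, \emph{To an effective local Langlands correspondence}, Mem. Amer. Math. Soc. 231 (2014).

\bibitem[BK93]{BK93} C. Bushnell, P. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129 (1993).

\bibitem[BK98]{BK98} C. Bushnell, P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).

\bibitem[BK99]{BK99} C. Bushnell, P. Kutzko, \emph{Semisimple types in $\GL_n$}, Compos. Math. 119 (1999).

\bibitem[CB04]{CB04} W. Crawley-Boevey, \emph{Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity}, Publ. Math. IH\'ES 100 (2004).

\bibitem[CB10]{CB10} W. Crawley-Boevey, \emph{Kac's theorem for weighted projective lines}, J. Eur. Math. Soc. 12 (2010).

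\bibitem[CR]{CR} C. Cunningham, D. Roe, \emph{Commutative character sheaves and geometric types for supercuspidal representations}, arXiv:1605.08820.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Fu]{Fu} L. Fu, \emph{Deformations and rigidity of $\ell$-adic sheaves}, Adv. Math. 351 (2019).

\bibitem[Ha]{Ha} Z. Halasi, \emph{On the characters and commutators of finite algebra groups}, J. Algebra 275 (2004).

\bibitem[HNY]{HNY} J. Heinloth, B. C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).

\bibitem[JKY]{JKY} K. Jakob, M. Kamgarpour, L. Yi, \emph{Airy sheaves for reductive groups}, Proc. London Math. Soc. 126 (2023).

\bibitem[KXY]{KXY} M. Kamgarpour, D. Xu, L. Yi, \emph{Hypergeometric sheaves for classical groups via geometric Langlands}, arXiv:2201.08063.

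\bibitem[KY]{KY} M. Kamgarpour, L. Yi, \emph{Geometric Langlands for hypergeometric sheaves}, Trans. Amer. Math. Soc. 374 (2021); arXiv:2006.10870.

\bibitem[Ka]{Ka} N. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139 (1996).

\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Mac]{Mac} I. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press (1995).

\bibitem[MS]{MS} A. M\'inguez, V. S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $\GL_n$ sur un corps local non archim\'edien}, Proc. London Math. Soc. 109 (2014).

\bibitem[ST]{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).

\bibitem[SZ]{SZ} P. Schneider, E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999).

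\bibitem[SeSt]{SeSt} V. S\'echerre, S. Stevens, \emph{Block decomposition of the category of $\ell$-modular smooth representations of $\GL_n(F)$ and its inner forms}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[Si]{Si} P. Siemon, \emph{Stacks of parabolic vector bundles in the geometric Langlands program}, arXiv:2611.31485.

\bibitem[Sk]{Sk} D. Skodlerack, \emph{Semisimple characters for inner forms I: $\GL_m(D)$}, Algebr. Represent. Theory 25 (2022); arXiv:1703.04904.

\bibitem[St]{St} S. Stevens, \emph{Semisimple characters for $p$-adic classical groups}, Duke Math. J. 127 (2005).

\bibitem[Yun]{Yun} Z. Yun, \emph{Rigidity in automorphic representations and local systems}, Current Developments in Mathematics 2013, 73--168.

\end{thebibliography}

\end{document}
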